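\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Zilber--Pink for small Mumford--Tate groups]{Exceptional Hodge classes along a curve: the Zilber--Pink conjecture for small Mumford--Tate groups}
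\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Preliminary Notes}

\subsection*{\emph{Leitfaden}}
Richard's article \cite{Ric17} studies compact groups acting on Bruhat--Tits buildings. Its purpose, carried out in \cite{RY17}, is the Andr\'e--Pink conjecture. That conjecture is the case of the Zilber--Pink conjecture in which the abelian variety is fixed up to isogeny. Here we let the abelian variety vary.

For a Hodge generic curve in a Shimura variety, the Zilber--Pink conjecture predicts that only finitely many points lie on special subvarieties of codimension at least two. We prove this, in abelian type with $\Q$-simple adjoint group, for the points whose Mumford--Tate group is small in a group-theoretic sense. Nothing is assumed on the degenerations of the curve, which may be complete. In particular:
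\begin{itemize}
\item a Hodge generic curve in $\cA_g$ has only finitely many fibres with endomorphism ring $\Z$ and an exceptional Hodge class on some power;
\item the whole conjecture holds for Hodge generic curves in the compact unitary Shimura varieties attached to division algebras of odd degree over an imaginary quadratic field.
\end{itemize}
All curves are defined over $\Qb$. We do not prove the conjecture for all curves. Large groups, such as $\mathrm{Sp}_2\times\mathrm{Sp}_{2g-2}$, are covered only when the curve has one sufficiently special fibre.

\subsection*{Perspective}
For points of bounded degree, finiteness follows from Cadoret--Tamagawa \cite{CT13}. In general, the Pila--Zannier strategy calls for a height bound that is polynomial in the degree. Andr\'e \cite{And89} obtained such bounds from $G$-functions centred at a point of multiplicative degeneration. Daw--Orr \cite{DO23} and Urbanik \cite{Urb23}, among others, extended his method, still assuming a degeneration.

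Without degeneration, Habegger--Pila \cite{HP12} treated asymmetric curves in $Y(1)^n$. Recently Papas \cite{Pap26} treated curves in $Y(1)^3$, and \cite{OAI26} treats the fibres of type $E\times\mathrm{CM}$ on curves in $\cA_2$. These results concern endomorphisms. We know of no earlier finiteness theorem, in unbounded degree, for exceptional Hodge classes on the fibres with endomorphism ring $\Z$ of an arbitrary curve.

\section*{Introduction}

If there are infinitely many exceptional points of a given type, we take one of them, $x_0$, as base point. The height of another one, $x$, is the sum over all places $w$ of the proximity of $x$ to $x_0$. When $x$ is $w$-adically close to $x_0$, the two Tate modules are identified by an element $s_w$ of the monodromy group. Runge's method, on a level cover, shows that $s_w$ cannot lie in a fixed hypersurface for a substantial part of the height.

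A Frobenius element at $w$ provides such a hypersurface. It may move $x$ to a conjugate $x'$, and so we first obtain only a relation between $s_w$ and its analogue $s'_w$ for $x'$. Runge's method in two variables then puts $(x,x')$ on a curve of small degree. A second application, at a higher level, shows that the two adjoint local systems are isomorphic on that curve. Frobenius now defines an automorphism that normalises both Mumford--Tate groups. It is not the identity, for a crystalline reason. This is impossible when the two groups are small and in general position.

Several ingredients are borrowed. The distribution of the height among the branches of a cover is Weil's decomposition theorem, see \cite{Bom83}. Bilu--Parent \cite{BP11} apply Runge's method to modular covers. Centring at a special fibre goes back to Beukers \cite{Beu93} and Andr\'e, and has been used by Papas for unlikely intersections. Pairs of conjugate points, and the alternative that such a pair lies on a Hecke curve, appear in \cite{Pap26}. Proposition~\ref{tensors} extends the Masser--W\"ustholz estimate to Hodge tensors, through a quantitative form of \cite[Th\'eor\`eme D.1]{Ric17}. A generalisation of that estimate is also obtained in \cite{BBDU26}, and we claim no priority for it.

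\section{Hypotheses and Statement}

We regard $\Qb$ as a subfield of $\CC$. Let $C$ be a smooth connected curve over $\Qb$. Let $\cA\to C$ be a polarised abelian scheme of relative dimension $g$, with fibres $A_x$ and generic Mumford--Tate group $G$. We assume:
\begin{equation}\tag{$\ast$}\label{hyp}
\text{$\cA$ is not isotrivial, and $G^\ad$ is $\Q$-simple.}
\end{equation}
After a finite \'etale cover, which we make once and for all, the monodromy group is a Zariski dense subgroup of $M=G^{\mathrm{der}}$ \cite{And92}. Put $\g=\Lie M$. A Hodge generic curve in a Shimura variety of abelian type with $\Q$-simple adjoint group has a finite cover carrying such a family.

For $x\in C(\Qb)$, parallel transport embeds $\MT(A_x)$ in $G$. Let $H_x$ be its image in $G^\ad\subset\Aut(\g)$, which is well defined up to conjugacy. For the Hodge structure at $x$, put
\[
d(x)=\dim\g^{-1,1}-\dim(\Lie H_x)^{-1,1}.
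\]
This is the codimension of the smallest special subvariety through $x$ in the Shimura variety of $G$. We call $x$ \emph{unlikely} if $d(x)\ge2$.

Two connected reductive subgroups $H_0$ and $H$ of $G^\ad_\CC$ are \emph{disjoint} if, for all $n_0,n\in\Aut(\g_\CC)$ normalising $H_0$ and $H$ respectively,
\begin{equation}\tag{$\ast\ast$}\label{disj}
n_0H_0\cap s(nH)s^{-1}\subset\{1\}\quad\text{for all $s$ in a dense open subset of $G^\ad_\CC$.}
\end{equation}
This depends only on the two conjugacy classes. It holds if the normaliser of $H_0$ in $\Aut(\g_\CC)$ meets a generic conjugate of the normaliser of $H$ trivially.

Fix a number field $K$ over which $C$ is defined, and a Weil height $h$ on $C$ attached to an ample divisor of its compactification.

\begin{theorem}\label{main}
Assume \eqref{hyp}, and let $x_0\in C(\Qb)$.
\begin{enumerate}
\item There are constants $c,\kappa$ such that $h(x)\le c\,[K(x):K]^\kappa$ for all $x\in C(\Qb)$ such that $H_x$ is disjoint from $H_{x_0}$.
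\item Only finitely many of these points $x$ are unlikely.
\item There are only finitely many unlikely points $x\in C(\Qb)$ such that $H_x$ is disjoint from itself.
\end{enumerate}
\end{theorem}

Assertion (3) does not involve $x_0$. Appendix~\ref{groups} checks \eqref{disj} in three situations, with the following results.

\begin{corollary}\label{siegel}
Suppose that $\cA$ is not isotrivial and that $G=\mathrm{GSp}_{2g}$. Only finitely many $x\in C(\Qb)$ satisfy $\End(A_x)=\Z$ and $\MT(A_x)\ne\mathrm{GSp}_{2g}$.
\end{corollary}

\begin{corollary}\label{kottwitz}
Let $S$ be a unitary Shimura variety attached to a central division algebra of odd degree over an imaginary quadratic field, of any signature. A Hodge generic curve in $S$ defined over $\Qb$ meets the union of all special subvarieties of codimension at least two in a finite set.
\end{corollary}

\begin{corollary}\label{k3}
Consider a non-isotrivial family of polarised K3 surfaces over $C$. Suppose that the generic transcendental Hodge structure has rank $n\ge5$, $n\ne8$, and endomorphism algebra $\Q$. If one fibre over $\Qb$ has transcendental rank $n_0$, then only finitely many fibres over $\Qb$ have transcendental rank at most $n-n_0$.
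\end{corollary}

For example, a Lefschetz pencil of quartic surfaces over $\Qb$ through the Fermat quartic has only finitely many smooth members of Picard number at least three.

Section~\ref{notation} fixes notation and reduces the theorem to Proposition~\ref{height}. Section~\ref{props} gathers independent statements, and Section~\ref{proof} combines them to prove Proposition~\ref{height}.

\section{Notation}\label{notation}

Implied constants depend only on $\cA\to C$, on $x_0$ and on the fixed choices below. A quantity is $T^{O(1)}$ if it is at most $(2T)^c$ for such a constant $c$. Heights are absolute and logarithmic. The \emph{size} of a polynomial or of an algebraic function is defined in Appendix~\ref{sizes}.

\subsection*{The family}
Assertions (1) and (2) are unaffected by finite \'etale covers of $C$, by the removal of points other than $x_0$, and by finite extensions of $K$. So we assume that $C$ is affine and carries a regular function $t$ with a simple zero at $x_0$. We assume that $\cA[3]$ is constant, that $K$ is Galois over $\Q$, and that all these data, including the $3$-torsion sections, are defined over $K$. For $x\in C(\Qb)$ distinct from $x_0$, we write from now on
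\[
D=[K(x):K],\qquad h=\max\{3,h(t(x))\}.
\]

Let $\Lambda=H_1(A_{x_0},\Z)$ and let $\Gamma\subset\GL(\Lambda)$ be the monodromy group. After a further cover, $\Gamma$ lies in the image of $\widetilde M(\Q)$, where $\widetilde M$ is the simply connected cover of $M$. The letter $N$ denotes a large prime. By strong approximation \cite{Nor87}, the image $\Gamma_N$ of $\Gamma$ in $\GL(\Lambda/N)$ is the image of $\widetilde M(\mathbf F_N)$.

The family has finitely many conjugates under $\Gal(K/\Q)$. By \cite{Del82}, conjugation identifies the generic Mumford--Tate groups over each $\Q_\ell$, and it identifies the $\ell$-adic geometric monodromy groups. So each conjugate family has monodromy Zariski dense in its derived generic Mumford--Tate group. We make the choices below for all the conjugates.

\subsection*{Frames}
Fix a semialgebraic triangulation of the compactification of $C(\CC)$, with $x_0$ and the punctures among its vertices. On each open simplex in $C(\CC)$, identify $H_1(A_x,\Z)$ with $\Lambda$ by one choice of parallel transport, taking the identity at $x_0$. We call this the \emph{standard frame}. The Hodge metric grows like a power of a logarithm at the punctures \cite{Sch73}. Hence, by Liouville's inequality:
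\begin{equation}\label{metric}
\text{the Hodge norm at $x$ is within a factor $(Dh)^{O(1)}$ of a fixed norm on $\Lambda_\R$.}
\end{equation}

\subsection*{Hodge tensors}
Let $\g_\Z=\g\cap\End\Lambda$ and $\mathsf T=\bigoplus_{j\le j_0}\g_\Z^{\otimes j}$. Let $I_x\subset\mathsf T$ be the lattice of Hodge tensors at $x$, that is, of invariants of $H_x$. Write $I_0=I_{x_0}$. The groups $H_x$ are reductive and form finitely many conjugacy classes (Lemma~\ref{types}). So we can choose $j_0$ such that every $H_x$ is the pointwise stabiliser of $I_x$ in $\Aut(\g)$. The negative of the Killing form induces a pairing $\langle\ ,\ \rangle$ on $\mathsf T$. On $I_x$ it is the Hodge metric.

For $\tau\in\Gal(\Qb/\Q)$, let $\tau_*:T_\ell A_x\to T_\ell(A_x^\tau)$ be the induced isomorphism. Hodge classes on abelian varieties are absolute \cite{Del82}. So $\tau_*$ restricts to an isometry $I_x\to I_{\tau x}$ that is independent of $\ell$. The group $\Gal(\Qb/K(x))$ acts on Hodge tensors through finite groups that are trivial modulo $3$, hence trivially. Thus this isometry depends only on the restriction of $\tau$ to $K(x)$.

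\subsection*{Places}
The absolute value at a place $w$ of $\Qb$ extends a standard one on $\Q$. The places above each place of $\Q$ carry their Galois invariant probability measure, so that $h(\alpha)=\int\log^+|\alpha|_w\,dw$.

Expand the affine coordinates of $C$ at $x_0$ as power series in $t$. There are a finite set $S_0\ni\infty$ of places of $\Q$ and radii $r_w\le1$, depending only on the place below $w$ and equal to $1$ outside $S_0$, such that these series converge for $|t|_w<r_w$. They parametrise a $w$-adic disc $U_w$ in $C$. We enlarge $S_0$ so that, for $p\notin S_0$:
\begin{itemize}
\item $p\ge5$ and $p$ is unramified in $K$;
\item the family and its conjugates have good reduction at $p$, and $U_w$ is the residue disc of $x_0$ for $w\mid p$;
\item the orthogonal projector $\End(\Lambda)_\Q\to\g$ for the trace form is $p$-integral.
\end{itemize}

Put $\lambda_w(x)=-\log|t(x)|_w$ if $x\in U_w$, and $\lambda_w(x)=0$ otherwise. The \emph{weight} of a set $\cW$ of places is $\int_\cW\lambda_w(x)\,dw$. As $\lambda$ is a Weil function for the divisor $x_0$, there is $c_0>0$ such that
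\begin{equation}\label{total}
c_0h-O(1)\le\int\lambda_w(x)\,dw\le h.
\end{equation}

Suppose that $w$ lies outside $S_0\cup\{N\}$ and that $x\in U_w$. Then $A_x$ and $A_{x_0}$ have the same reduction at $w$, which gives an isomorphism
\[
s_w:T_NA_x\longrightarrow T_NA_{x_0}.
\]
In the standard frame, $s_w$ lies in the $N$-adic closure of $\Gamma$. Indeed, the \'etale cover of frames of $\cA[N^j]$ splits over $U_w$, and each of its sections over this disc stays in one geometric component of the cover.

\begin{proposition}\label{height}
If $H_x$ is disjoint from $H_{x_0}$, then $h\le(D\log h)^{O(1)}$.
\end{proposition}

\begin{proof}[Deduction of Theorem~\ref{main}]
Assertion (1) is immediate, and (2) then follows from Proposition~\ref{count}. Suppose that the set in (3) is infinite. By Lemma~\ref{types}, infinitely many of its points have conjugate groups $H_x$. Taking one of them for $x_0$ contradicts (2).
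\end{proof}

\section{Propositions}\label{props}

The statements of this section can be read separately, as Section~\ref{proof} calls for them.

\begin{proposition}[Size of Hodge tensors]\label{tensors}
Let $\m=\Lie\MT(A_x)$. In the standard frame, the Pl\"ucker vector $p_x$ of the lattice $\m\cap\End\Lambda$ has norm $(Dh)^{O(1)}$. Hence $I_x\otimes\Q$ has a basis of vectors of $I_x$ of norm $(Dh)^{O(1)}$.
\end{proposition}

\begin{proof}
Write $V=\Lambda_\Q$ and $L=K(x)$. Let $\delta$ be the absolute discriminant of the trace form on $\m\cap\End\Lambda$. As $\m_\R$ is stable under taking adjoints for the Hodge metric, $p_x$ has Hodge norm $\delta^{1/2}$. By \eqref{metric} it suffices to bound $\delta$.

Let $R\subset\End V$ be the algebra generated by $\MT(A_x)$. It is the commutant of $\End(A_x)$. By Faltings \cite{FW84}, there is an order $\cO\subset R$ such that, for every $\ell$, the image of $\Gal(\Qb/L)$ spans $\cO\otimes\Z_\ell$. Left multiplication by the complex structure makes $B=R_\R/\cO$ an abelian variety over $L$. It is $L$-isogenous to an abelian subvariety of $A_x^{2g}$, and $\End B=\cO^{\mathrm{op}}$.

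The Faltings height of $A_x$ is $O(h)$. By the isogeny theorem \cite{GR14}, and the lower bound for the Faltings height of a complement of $B$, that of $B$ is $O(h+\log D)$. Also by \cite{GR14}, $B$ has a polarisation of degree $(Dh)^{O(1)}$. The discriminant of an endomorphism ring is polynomially bounded by the Faltings height, the degree of the field and the degree of a polarisation \cite{MW94}. So the discriminant $\delta_\cO$ of $\cO$, for the regular trace, is $(Dh)^{O(1)}$.

By Lemma~\ref{types}, $\MT(A_x)$ is conjugate over $\CC$ to one of finitely many split groups $\mathcal H\subset\GL_{2g}$. We choose each with a Chevalley model acting on $\Z^{2g}$. Let $\delta_{\mathcal H}\neq0$ be the corresponding discriminant.

Fix $\ell$. Over a large finite extension $E$ of $\Q_\ell$, identify $(V_E,\MT(A_x)_E)$ with $(E^{2g},\mathcal H_E)$. The Galois image is compact, so it fixes a point of the building of $\mathcal H_E$. After enlarging $E$ it is therefore conjugate into $\mathcal H(O_E)$ \cite[Proposition~8]{Ser96}. This gives an $\cO$-stable $O_E$-lattice $\Lambda_1\subset V_E$ for which $\m_E\cap\End\Lambda_1$ has discriminant $\delta_{\mathcal H}$.

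We may assume that $R_E$ is split. Let $\cO'$ be a maximal order containing $\cO\otimes O_E$, so that $\delta_\cO\cO'\subset\cO\otimes O_E$. Put $\Lambda_E=\Lambda\otimes O_E$. The $\cO'$-modules $\cO'\Lambda_1$ and $\cO'\Lambda_E$ are isomorphic. So they differ by an element $z$ commuting with $R$, and
\[
\delta_\cO\Lambda_E\subset z\Lambda_1\subset\delta_\cO^{-1}\Lambda_E .
\]
Since $z$ centralises $\m$, we get $v_\ell(\delta)\le v_\ell(\delta_{\mathcal H})+4\dim\m\cdot v_\ell(\delta_\cO)$. The product over $\ell$ bounds $\delta$. Finally $I_x\otimes\Q$ is the subspace killed by $\m$, so Cramer's rule gives the last assertion.
\end{proof}

\begin{proposition}\label{invariant}
If $j_0$ is large enough and $H_x$ is disjoint from $H_{x_0}$, there are $u\in I_x$ and $u_0\in I_0$, of norm $(Dh)^{O(1)}$, such that $\beta(s)=\langle su,u_0\rangle$ is not constant on $M$.
\end{proposition}

\begin{proof}
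Every regular function on $G^\ad$ that is invariant under $H_{x_0}\times H_x$ is a linear combination of such matrix coefficients, for $j_0$ large. By Lemma~\ref{types} and Proposition~\ref{tensors}, it suffices to find one non-constant invariant function.

If there is none, there is only one closed double coset. Generic double cosets of reductive subgroups are closed \cite{Lun72}, so $G^\ad=H_{x_0}H_x$. The groups $H_{x_0}\cap sH_xs^{-1}$ are then all conjugate, hence all trivial by \eqref{disj}. But the Hodge cocharacters at $x$ and $x_0$ are conjugate and non-trivial, a contradiction.
\end{proof}

Let $C_N\to C$ be the connected Galois cover with group $\Gamma_N$. Its points over $y$ are the isomorphisms $A_y[N]\to\Lambda/N$ given by parallel transport. The standard frame gives a point $\tilde x\in C_N$ over $x$. For a function $z$ on $C_N$ and $s\in\Gamma_N$, let $z_s$ be the expansion of $z$ in $t$ at the point $s^{-1}$ over $x_0$.

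\begin{proposition}[Level covers]\label{covers}
There is a generator $z$ of $\Qb(C_N)$ over $\Qb(C)$, regular over $x_0$ and of size $N^{O(1)}$, with the following property. Outside a $\Gal(\Qb/K(x))$-stable set of places of weight $N^{O(1)}$, each $w$ with $x\in U_w$ determines an element $\bar s_w\in\Gamma_N$ such that:
\begin{enumerate}
\item $z$ is regular at $\tilde x$, and $z_{\bar s_w}(t(x))$ converges $w$-adically to $z(\tilde x)$;
\item $\bar s_{\sigma w}=\sigma_*\bar s_w\sigma_*^{-1}$, as maps $A_x[N]\to A_{x_0}[N]$, for $\sigma\in\Gal(\Qb/K(x))$;
\item $\bar s_w$ is the reduction of $s_w$ if $w$ lies outside $S_0\cup\{N\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Embed $\cA$ in a projective space over $C$ by a symmetric line bundle. Torsion points of $A_y$ have height $O(h(t(y))+1)$ \cite{Sil83}. Choose a linear form with integer coefficients of absolute value $N^{O(1)}$ that does not vanish on $A_{x_0}[N]$. In the corresponding affine chart, the coordinates of the $N$-torsion sections are algebraic functions of $t$. They have size $N^{O(1)}$ by Lemma~\ref{interpolation}.

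A point of $C_N$ determines $2g$ torsion points. Let $z$ be a linear combination of their coordinates, with integer coefficients of absolute value $N^{O(1)}$, that separates the points over $x_0$. It is a generator, and it has size $N^{O(1)}$ by the same lemma.

The expansions at $x_0$ of the coordinates of the $N$-torsion sections form a $\Gal(\Qb/K)$-stable set. By Eisenstein's theorem (Appendix~\ref{sizes}), they converge for $|t|_w<A_w^{-1}$, where $(A_w)$ is a $\Gal(\Qb/K)$-invariant adelic constant of height $N^{O(1)}$. The places with $\lambda_w(x)\le\log A_w$ have weight $N^{O(1)}$.

At any other place, continuation of the torsion sections along the disc $|t|_w\le|t(x)|_w$ gives an isomorphism $\bar s_w:A_x[N]\to A_{x_0}[N]$. The continuation of the frame $\tilde x$ stays in the component $C_N$, so $\bar s_w\in\Gamma_N$. The three properties follow from the construction.
\end{proof}

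In the next statement $r\in\{1,2\}$. We write $\mathbf t=(t,t')$ if $r=2$, and $\mathbf t=t=t'$ if $r=1$. The norm $\|\cdot\|_w$ is the maximum of the absolute values of the coordinates.

\begin{proposition}[Runge's method]\label{runge}
Let $T\ge2$, let $n,n'\le T$ be positive integers, and let $T^{-1}\le\theta\le1$. Let $\mathbf t:X\to\mathbf A^r$ be a dominant morphism from an irreducible variety of dimension $r$ over $\Qb$. Suppose given:
\begin{itemize}
\item rational functions $z,z'$ on $X$ that are algebraic functions of $t$ and $t'$ respectively, of size at most $T$, such that the $z^iz'^j$ with $0\le i<n$ and $0\le j<n'$ are linearly independent over $\Qb(\mathbf t)$;
\item a set $\Sigma\subset\Qb[[t]]\times\Qb[[t']]$ of at most $\theta nn'$ pairs of algebraic series of size at most $T$;
\item a point $Q\in X(\Qb)$ where $z,z'$ are regular, such that the coordinates of $\xi=\mathbf t(Q)$ have height at most $h_1$;
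\item a measurable set $\cW$ of places, at each of which $\|\xi\|_w<1$ and some pair of $\Sigma$ converges at $\xi$ to $(z(Q),z'(Q))$.
\end{itemize}
Then either $\xi$ is a zero of a non-zero polynomial of size $T^{O(1)}$, or
\[
\int_\cW-\log\|\xi\|_w\,dw\le6\,\theta^{1/r}h_1+T^{O(1)}.
\]
\end{proposition}

\begin{proof}
There is a constant $c$ such that $z(Q)$ and $z'(Q)$ have height at most $T^c(h_1+1)$. Put $k=\lceil2T^{c+1}\rceil$ and $m=\lfloor k\theta^{-1/r}\rfloor$.

We look for a polynomial $f(\mathbf t,Z,Z')\ne0$, of degree at most $k$ in each coordinate of $\mathbf t$ and of degrees less than $n,n'$ in $Z,Z'$, such that $f(\mathbf t,y,y')$ vanishes to order $m$ at the origin for all $(y,y')\in\Sigma$. There are $(k+1)^rnn'$ unknowns and at most $m^r\theta nn'\le k^rnn'$ equations. By Eisenstein's theorem and Cramer's rule, there is a solution of size $T^{O(1)}$. We scale it so that one coefficient is $1$.

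The function $f(\mathbf t,z,z')$ on $X$ is non-zero. Let $\alpha$ be its value at $Q$. Two resultants show that its minimal polynomial over $\Qb[\mathbf t]$ has size $T^{O(1)}$. If $\alpha=0$, then $\xi$ is a zero of the constant term of that polynomial, which is the first alternative.

Suppose $\alpha\ne0$. We have $h(\alpha)\le3kh_1+T^{O(1)}$. Eisenstein's theorem gives adelic constants $A,B$ of height $T^{O(1)}$ such that $|\alpha|_w\le B_w\|\xi\|_w^m$ whenever $w\in\cW$ and $\|\xi\|_w<A_w^{-1}$. The other places of $\cW$ contribute $T^{O(1)}$ to the integral. Since $h(\alpha^{-1})=h(\alpha)$, the integral is at most $(3k/m)h_1+T^{O(1)}$. Finally $m\ge\frac12k\theta^{-1/r}$.
\end{proof}

\begin{corollary}\label{weil}
Let $N^{-1}\le\theta\le1$. If $\Sigma\subset\Gamma_N$ has density at most $\theta$, the places with $\bar s_w\in\Sigma$ have weight at most $6\theta h+N^{O(1)}$.
\end{corollary}

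\begin{proof}
Take $r=1$, $X=C_N$, $n=\#\Gamma_N$, $n'=1$ and $z'=1$. In the first alternative $h=N^{O(1)}$, and \eqref{total} concludes.
\end{proof}

For the next statement, let $w$ be a place above $p\notin S_0$. Let $\tau\in\Gal(\Qb/\Q)$ be a \emph{Frobenius element} at $w$: it fixes $w$ and induces $a\mapsto a^p$ on the residue field. Put $A=A_{x_0}$, and denote by $A'$, $G'$, $\g'$ the objects attached to the $\tau$-conjugate family.

\begin{proposition}[Frobenius is not an integral Hodge class]\label{frobenius}
Let $a_0:\g\to\g'$ be an isomorphism of rational Lie algebras that respects the Hodge structures given by $A$ and $A'$. Suppose that $a_0$ maps $\g_\Z\otimes\Z_p$ onto $\g'_\Z\otimes\Z_p$. Then $\tau_*\ne a_0$ on $\g\otimes\Q_\ell$, for every $\ell\ne p$.
\end{proposition}

\begin{proof}
Suppose that $\tau_*=a_0$. The reduction $A'_w$ is $A_w^{(p)}$, and $\tau_*$ is induced by the relative Frobenius $F:A_w\to A'_w$.

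Let $f$ be the order of $\tau$ on $K$. Then $\tau^f$ is a Frobenius element over $K$. It acts on $\g\otimes\Q_\ell$ as the composite of $f$ Galois conjugates of the Hodge class $a_0$. This composite is a rational automorphism of $\g$ that preserves $\g_\Z\otimes\Z_p$, so its eigenvalues are units at $p$. They are also quotients of Weil numbers of the same weight, so they are units away from $p$, of complex absolute value $1$. Hence they are roots of unity. Frobenius being semisimple, a power of it acts trivially on $\g\otimes\Q_\ell$.

The graph of $a_0$ is the Lie algebra of a connected semisimple subgroup $M''$ of $G\times G'$, normalised by $\MT(A\times A')$. Put $G''=M''\cdot\MT(A\times A')$. The normaliser of the graph in $\Lie(G\times G')$ is the sum of the graph and the centre. So $G''$ has derived group $M''$, and it defines a Shimura datum of Hodge type. A power of Frobenius is central in $G''(\Q_\ell)$.

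Let $J$ be the $\Q$-group of self-quasi-isogenies of $A_w\times A'_w$ over $\overline{\mathbf F}_p$ that fix the \'etale and crystalline realisations of the tensors defining $G''$. By \cite[Theorem~6]{KMS22}, $J_{\Q_\ell}$ is the centraliser in $G''_{\Q_\ell}$ of a sufficiently divisible power of Frobenius. So it is all of $G''_{\Q_\ell}$. By dimension, $J$ is also the whole of $G''$ in the crystalline realisation. Thus the derived algebra of $\Lie J$ spans the graph of $a_0$ in both realisations.

Its elements are pairs $(v,v')$ of rational endomorphisms of $A_w$ and $A'_w$. The $\ell$-adic realisation shows that $v'F=Fv$. Put
\[
\mathsf H=H^1_{\mathrm{dR}}(A/W),\qquad \mathsf H'=H^1_{\mathrm{dR}}(A'/W),\qquad W=W(\overline{\mathbf F}_p).
\]
It follows that the de Rham realisation of $a_0^{-1}$ is $X\mapsto F^*X(F^*)^{-1}$.

Extend $a_0$ and $a_0^{-1}$ by zero on the orthogonal complements of $\g$ and $\g'$. They become Galois equivariant maps between $\End T_pA$ and $\End T_pA'$. The $p$-adic comparison isomorphism takes them to their de Rham realisations \cite{Bla94}. The filtrations have length $2\le p-2$, so these realisations are integral \cite{FL82}. Hence conjugation by $F^*$ maps $\g'_{\mathrm{dR}}\cap\End\mathsf H'$ \emph{onto} $\g_{\mathrm{dR}}\cap\End\mathsf H$.

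The family is not isotrivial, so the first lattice has a primitive element $X$ in $\Fil^1$. It kills $\Fil^1\mathsf H'$ and maps $\mathsf H'$ into $\Fil^1\mathsf H'$. By strong divisibility,
\[
(F^*)^{-1}\mathsf H=\mathsf H'+p^{-1}\Fil^1\mathsf H'.
\]
So $F^*X(F^*)^{-1}\mathsf H\subset F^*\Fil^1\mathsf H'\subset p\mathsf H$. The image of $X$ is thus not primitive, a contradiction.
\end{proof}

\begin{proposition}[Counting]\label{count}
For any $c$ and $\kappa$, only finitely many unlikely points satisfy $h\le cD^\kappa$.
\end{proposition}

\begin{proof}
This is the Pila--Zannier argument. By Northcott's theorem it suffices to bound $D$. The $D$ conjugates $y$ of $x$ over $K$ are unlikely, because the Hodge numbers of $\Lie\MT(A_y)$ can be read in de Rham cohomology \cite{Del82}. A fixed proportion of them lie in one open simplex $\Omega$. By Proposition~\ref{tensors}, their vectors $p_y\in\mathsf P=\bigwedge^{\dim\m}\End\Lambda$ have norm $D^{O(1)}$.

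Let $\check X$ be the compact dual of the period domain of $G$. Let $\mathcal Z\subset\mathsf P_\CC\times\check X$ be the constructible set of pairs $(p,F^\bullet)$ such that $p\in F^0$ and the map
\[
\g_\CC/F^0\to\mathsf P_\CC/F^0,\qquad X\mapsto Xp,
\]
has rank at least $2$. The kernel of this map is the tangent space of the locus where $p\in F^0$. So each fibre of $\mathcal Z$ over $\mathsf P_\CC$ has codimension at least $2$ in $\check X$.

The normaliser of the Lie algebra $\m$ is the sum of $\m$ and its centraliser, and the centraliser has type $(0,0)$. So at $(p_y,F_y^\bullet)$ the rank is $d(y)$, and this pair lies in $\mathcal Z$.

The period map on $\Omega$ is definable in $\R_{\mathrm{an},\exp}$, by the nilpotent orbit theorem \cite{Sch73}. Apply \cite[Corollary~7.2]{HP16} to the set of $(p,y)\in\mathsf P_\R\times\Omega$ with $(p,F_y^\bullet)\in\mathcal Z$. For large $D$, it gives a continuous path in this set along which $p$ is semialgebraic and $y$ is not constant. The complex Zariski closure of the values of $p$ has dimension at most $1$. So the periods along the path lie in a proper subvariety of $\check X$.

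By analytic continuation, so does the whole period image of the universal cover of $C(\CC)$. This is absurd, because the Zariski closure of that image is stable under $\Gamma$, hence under $M(\CC)$.
\end{proof}

\section{Proof}\label{proof}

We prove Proposition~\ref{height}. Put $P=D\log h$. Suppose that $x$ runs through a sequence of points, with $H_x$ disjoint from $H_{x_0}$, along which $\log h/\log P\to\infty$. Then $h$ and $P$ tend to infinity. We pass to subsequences freely.

A positive number is \emph{small} if it is $P^{O(1)}$. A set of places is \emph{heavy} if its weight is at least $h/P^a$ for some fixed $a$. It is \emph{negligible} if, for every fixed $a$, its weight is eventually at most $h/P^a$. The set of all places is heavy by \eqref{total}, and a set of small weight is negligible. If a heavy set is covered by a small number of sets, one of them is heavy. For small $N$, we discard the exceptional set of Proposition~\ref{covers} without comment.

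The following remark will choose all our primes. Let $f$ be a polynomial in the matrix entries, of bounded degree, with integer coefficients of small height. If $f\ne0$ on $M$, then $f(\gamma)\ne0$ for some $\gamma$ in a fixed finite subset of $\Gamma$. The integer $f(\gamma)$ has a small number of prime factors. By Chebyshev's estimate and the Lang--Weil bound, for any fixed $a$:
\begin{equation}\label{prime}
\text{there is a small prime $N>P^a$ such that $\{f=0\}$ has density $O(1/N)$ in $\Gamma_N$.}
\end{equation}
If $f$ is not constant on $M$, a difference $f(\gamma)-f(\gamma_1)$ gives the same bound for all level sets of $f$ modulo $N$. We may also require $N$ to avoid a given set of primes of small cardinality.

Let $\beta(s)=\langle su,u_0\rangle$ be given by Proposition~\ref{invariant}. The remark applies to it.

\subsection*{Step 1: a few rational places carry little weight}
Let $S$ be a set of places of $\Q$, of small cardinality. We claim that the places above $S$ form a negligible set.

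The group $\Gal(\Qb/K(x))$ fixes $u$ and $u_0$. By Proposition~\ref{covers}(2), $\beta(\bar s_w)\in\Z/N$ depends only on the restriction of $w$ to $K(x)$. So, for $w$ above $S$, the element $\bar s_w$ lies in a union of at most $[K(x):\Q]\cdot\#S$ level sets of $\beta$. Choose $N$ by \eqref{prime}. By Corollary~\ref{weil}, the weight is $O(D\,\#S\cdot h/N)+N^{O(1)}$. The exponent $a$ in \eqref{prime} is arbitrary, so the claim follows.

\subsection*{Step 2: a conjugate point}
By Step 1 we may discard the places above $S_0$. There is then an embedding $\iota:K(x)\to\Qb$ for which the following set is heavy:
\[
\cW=\{w\text{ outside }S_0:\ x\in U_w,\text{ and some Frobenius element $\tau$ at $w$ extends $\iota$}\}.
\]
Denote the conjugates under $\iota$ by $C'$, $t'$, $x_0'$, $x'$, and so on. For $w\in\cW$ we have $x'\in U'_w$ and $|t'(x')|_w=|t(x)|_w$. Since $\tau$ fixes $w$, it commutes with reduction. So, for every prime $N$ not below $w$,
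\begin{equation}\label{transport}
s'_w\circ\tau_*=\tau_*\circ s_w\qquad\text{on }T_NA_x .
\end{equation}
The images $\iota u$ and $\iota u_0$ under $\tau_*$ depend neither on $w$ nor on $N$. Put $\beta'(s')=\langle s'\iota u,\iota u_0\rangle$. Then \eqref{transport} gives $\beta(s_w)=\beta'(s'_w)$. Hence, outside a negligible set, the places $w\in\cW$ satisfy
\begin{equation}\label{sigma}
(\bar s_w,\bar s'_w)\in\Sigma_N=\{(s,s')\in\Gamma_N\times\Gamma'_N:\ \beta(s)=\beta'(s')\}.
\end{equation}
For $N$ chosen by \eqref{prime}, the set $\Sigma_N$ has density $O(1/N)$.

\subsection*{Step 3: the pair lies on a curve of small size}
Apply Proposition~\ref{runge} with $r=2$, $X=C_N\times C'_N$, $Q=(\tilde x,\tilde x')$, and the pairs $(z_s,z'_{s'})$ for $(s,s')\in\Sigma_N$. The second alternative bounds the weight of $\cW$, up to a negligible set, by $O(hN^{-1/2})+N^{O(1)}$. For $a$ large in \eqref{prime}, this is false. So $\Phi(t(x),t'(x'))=0$ for an irreducible polynomial $\Phi$ of small size. Both $t(x)$ and $t'(x')$ have height $h$, so $\Phi$ involves both variables.

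The roots $t'$ of $\Phi(t,t')=0$ are Puiseux series $\eta(v)$, where $t=v^e$ and $e$ is small. By Eisenstein's theorem, outside a negligible set, they all converge at every corresponding root of $t(x)$, and their leading terms dominate there. For each remaining $w\in\cW$ we then have $t'(x')=\eta(\xi)$, for one such series $\eta$ and one root $\xi$ of $\xi^e=t(x)$.

Replace $\cW$ by a heavy subset on which $(e,\eta,\xi)$ is constant. The order of $\eta$ is $e$. Otherwise the equality $|\eta(\xi)|_w=|\xi|_w^e$ would bound the weight of $\cW$ by $2e$ times the height of the leading coefficient of $\eta$, which is small.

The equations $t=v^e$ and $t'=\eta(v)$ define a formal arc in $\mathbf A^1\times C\times C'$ through $(0,x_0,x_0')$. Its Zariski closure is a curve of small degree. Let $Y$ be the normalisation of this curve, and let $o\in Y$ be the origin of the arc.

For $w\in\cW$, the arc converges on the disc $|v|_w\le|\xi|_w$ and projects into $U_w\times U'_w$. The disc is normal, so it maps to $Y$. It joins $o$ to one of the small number of points of $Y$ over $(\xi,x,x')$. Shrinking $\cW$ again, we assume that this point $y$ is independent of $w$.

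Let $\Delta\subset\Gamma\times\Gamma'$ be the image of $\pi_1(Y(\CC),o)$. Its two projections have small index. By Lemma~\ref{paths}, $\Delta$ is generated by matrices of small height, and transport along some path from $y$ to $o$ is a pair $(\gamma,\gamma')$ of small height. The covers of frames split over the $w$-adic disc, and each section stays in one geometric component of the cover of $Y$. Therefore, for $w\in\cW$ not above $N$,
\begin{equation}\label{coset}
(s_w,s'_w)\text{ lies in the $N$-adic closure of }\Delta\cdot(\gamma,\gamma').
\end{equation}

\subsection*{Step 4: the two families are dependent on $Y$}
Suppose that $\Hom_\Delta(\g,\g')=0$. By Lemma~\ref{goursat}, we can choose a new prime $N$ in \eqref{prime}, with $a$ as large as we wish, such that $\Delta$ maps onto $\Gamma_N\times\Gamma'_N$. The pull-back $X\to Y$ of $C_N\times C'_N$ is then connected. So the monomials $z^iz'^j$, with $i<\#\Gamma_N$ and $j<\#\Gamma'_N$, are linearly independent over $\Qb(Y)$.

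Apply Proposition~\ref{runge} with $r=1$ and the variable $v$. Take the point $Q=(y,\tilde x,\tilde x')$, and the pairs $\bigl(z_s(v^e),z'_{s'}(\eta(v))\bigr)$ for $(s,s')\in\Sigma_N$. These series have small size. The first alternative fails, because $h(\xi)=h/e$ is not small. By \eqref{sigma}, the second bounds the weight of $\cW$, up to a negligible set, by $O(h/N)+P^{O(1)}$. This contradicts the heaviness of $\cW$.

So $\Hom_\Delta(\g,\g')\ne0$. The Zariski closure of $\Delta$ in $G^\ad\times G'^{\,\ad}$ is thus a proper $\Q$-subgroup that maps onto both factors. The first factor is $\Q$-simple, and both are adjoint of the same dimension. So the closure is the graph of an isomorphism. Let $a_0:\g\to\g'$ be its differential.

An automorphism of $\g_\CC$ that commutes with $G^\ad$ is trivial. Hence $a_0$ is the only $\Delta$-equivariant isomorphism of Lie algebras, even over $\CC$. This has two consequences.

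First, equivariance is expressed by a bounded number of linear equations of small height. So $a_0$ has small height, by Lemma~\ref{elimination}.

Second, $a_0$ extends to a flat section of $\Hom(\g,\g')$ on $Y$. By the theorem of the fixed part, the Hodge circle takes it to other flat sections. These are again Lie algebra isomorphisms, so the section is fixed. It is therefore a morphism of Hodge structures at every point.

Its value at $y$ is $a_1=\gamma'^{-1}a_0\gamma$, which also has small height. By \eqref{coset},
\begin{equation}\label{graph}
s'_w\circ a_1=a_0\circ s_w\qquad\text{on }\g\otimes\Q_N .
\end{equation}

\subsection*{Step 5: conclusion}
Put
\[
\nu=a_1^{-1}\circ\iota\in\GL(I_x\otimes\Q),\qquad \nu_0=a_0^{-1}\circ\iota\in\GL(I_0\otimes\Q).
\]
The maps $\iota$ are isometries for the Hodge metrics. So, by Proposition~\ref{tensors} and \eqref{metric}, the spaces $I_x\otimes\Q$, $I_0\otimes\Q$ and the maps $\nu,\nu_0$ are given by rational numbers of small height.

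Let $\mathcal E\subset M$ be the constructible set of those $s$ for which there is $\varphi\in\Aut(\g)$ with
\[
\varphi\ne1,\qquad\varphi|_{I_x}=\nu,\qquad(s\varphi s^{-1})|_{I_0}=\nu_0 .
\]
The automorphisms that restrict to $\nu$, if there are any, form a coset $nH_x$ in which $n$ normalises $H_x$. The same holds for $\nu_0$ and $H_{x_0}$. So, by \eqref{disj}, $\mathcal E$ is not dense in $M$. By Lemma~\ref{elimination}, it lies in the zero set of a polynomial $f$ of bounded degree, non-zero on $M$, with integer coefficients of small height.

Choose $N$ by \eqref{prime} for this $f$, with $a$ large. The primes at which $a_0$ or $a_0^{-1}$ is not integral are small in number. By Step 1, we may remove from $\cW$ the places above them and above $N$.

Let $w\in\cW$, with Frobenius element $\tau$ extending $\iota$. Define two automorphisms of $\g\otimes\Q_N$: put $\varphi=a_1^{-1}\tau_*$, using $A_x$, and $\varphi_0=a_0^{-1}\tau_*$, using $A_{x_0}$. They restrict to $\nu$ and $\nu_0$. By \eqref{transport} and \eqref{graph},
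\[
\varphi_0=s_w\varphi s_w^{-1}.
\]
By Proposition~\ref{frobenius}, $\varphi_0\ne1$. So $s_w\in\mathcal E$, and $f(\bar s_w)=0$ in $\Z/N$.

By Corollary~\ref{weil}, $\cW$ has weight $O(h/N)+N^{O(1)}$. This contradicts its heaviness, and proves Proposition~\ref{height}.\qed

\appendix

\section{Sizes of algebraic functions}\label{sizes}

The \emph{size} of a non-zero polynomial over $\Qb$ is the maximum of its degree and of the projective height of its coefficients. The size of an algebraic function of $t$ is that of its irreducible equation in $\Qb[t,Z]$. In a bounded number of variables, factors and resultants of polynomials of size at most $T$ have size $T^{O(1)}$. The values above $\xi$ of an algebraic function of size at most $T$ have height at most $T^{O(1)}(h(\xi)+1)$.

An \emph{adelic constant} is a locally constant function $w\mapsto A_w\ge1$, equal to $1$ above almost all places of $\Q$. Its height is $\int\log A_w\,dw$. We use Eisenstein's theorem in the following form \cite{DvdP92,BB11}. If $\sum_{k\ge k_0}a_kt^{k/e}$ is algebraic of size at most $T$, with $e\le T$, there is an adelic constant of height $T^{O(1)}$ such that $|a_k|_w\le A_w^{k-k_0+1}$ for all $k$ and $w$.

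\begin{lemma}\label{interpolation}
Let $z$ have degree at most $T$ over $\Qb(t)$. Suppose that, for all but finitely many $\xi\in\Qb$, the values of $z$ above $\xi$ have height at most $T(h(\xi)+1)$. Then $z$ has size $T^{O(1)}$.
\end{lemma}

\begin{proof}
Let $b\in\Qb(t)$ be a coefficient of the monic minimal polynomial of $z$. Then $h(b(\xi))\le T^{O(1)}(h(\xi)+1)$ for almost all $\xi$. Letting $h(\xi)$ tend to infinity shows that $\deg b=T^{O(1)}$. The numerator and denominator of $b$ are determined, up to a common scalar, by the linear equations that give its values at $2\deg b+1$ roots of unity. Cramer's rule bounds their height.
\end{proof}

\begin{lemma}\label{elimination}
Let $X$ be a geometrically irreducible affine variety over $\Q$, and let $\mathcal E\subset\mathbf A^n\times X$ be a fixed constructible set over $\Q$. Let $b\in\Q^n$ have height at most $T$, with $T\ge1$.

If the fibre $\mathcal E_b$ is not dense in $X$, it lies in the zero set of a polynomial of degree $O(1)$, non-zero on $X$, with integer coefficients of height $O(T)$. If $\mathcal E_b$ is a single point, that point has height $O(T)$.
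\end{lemma}

\begin{proof}
The set $\mathcal E$ is a Boolean combination of the zero sets of finitely many polynomials $f_i$. Take the product of those $f_i(b,\cdot)$ that are non-zero on $X$, and clear denominators. Off the zero set of this product, membership in $\mathcal E_b$ is constant, so it fails. For the second assertion, apply the first to each coordinate projection.
\end{proof}

\section{Monodromy on a curve of small degree}

Let $Y$ be the normalisation of an irreducible curve of degree at most $T$ in $\mathbf A^1\times C\times C'$ that dominates $C$ and $C'$. Let $o\in Y$ lie over $(x_0,x_0')$, and let $\Delta\subset\Gamma\times\Gamma'$ be the image of $\pi_1(Y(\CC),o)$.

\begin{lemma}\label{paths}
The group $\Delta$ is generated by matrices of height $T^{O(1)}$. Every point of $Y(\CC)$ is joined to $o$ by a path whose transport, in the standard frames, has height $T^{O(1)}$.
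\end{lemma}

\begin{proof}
The closure of the curve lies in a fixed compact semialgebraic set, and is defined by equations of degree $T^{O(1)}$. So it has a triangulation with $T^{O(1)}$ simplices, compatible with its singular points, its points at infinity and the preimages of the simplices of $C$ and $C'$ \cite[Theorem~5.43]{BPR06}. Lift this triangulation to the normalisation.

We obtain generating loops, and connecting paths, that pass through $T^{O(1)}$ successive simplices. At each passage, the standard frames change by elements of a fixed finite subset of $\Gamma\times\Gamma'$.
\end{proof}

\begin{lemma}\label{goursat}
Suppose that $\Hom_\Delta(\g,\g')=0$. Then $\Delta$ maps onto $\Gamma_N\times\Gamma'_N$ for all primes $N$, with at most $T^{O(1)}$ exceptions.
\end{lemma}

\begin{proof}
The groups $\Gamma_N$ and $\Gamma'_N$ are perfect and generated by elements of order $N$. So they have no proper subgroup of index less than $N$. The projections of $\Delta$ have index $T^{O(1)}$, and so they are surjective modulo every larger prime $N$.

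If the image is not the whole product, Goursat's lemma gives a $\Delta$-compatible isomorphism between simple quotients of $\Gamma_N$ and $\Gamma'_N$. These are groups of Lie type in the same large characteristic. So the isomorphism comes from a field isomorphism and an isomorphism of adjoint algebraic groups \cite{Ste68}. It induces an equivariant $\mathbf F_N$-linear isomorphism between their Lie algebras, which are direct summands of $\g_\Z/N$ and $\g'_\Z/N$.

Thus the linear system defining $\Hom_\Delta(\g,\g')$ acquires a non-zero solution modulo $N$. So $N$ divides each of its maximal minors. By Lemma~\ref{paths}, one of these is a non-zero integer of height $T^{O(1)}$.
\end{proof}

\section{Disjoint subgroups}\label{groups}

\begin{lemma}\label{types}
The Mumford--Tate groups of abelian varieties of dimension $g$ form finitely many $\GL_{2g}(\CC)$-conjugacy classes. The groups $H_x$ form finitely many $G^\ad(\CC)$-conjugacy classes.
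\end{lemma}

\begin{proof}
A maximal torus of a Mumford--Tate group is generated by conjugates of the Hodge cocharacter, under the Weyl group and the Galois group. They have weights $0$ and $1$, and the diagonal torus has only finitely many such cocharacters. The roots are differences of weights, and the trace form determines the coroots. So there are finitely many possibilities for the root datum and the character of the representation.

The conjugates of a given reductive subgroup of $\GL_{2g}$ that lie in $G$ form finitely many $G$-classes, by Richardson's tangent space argument \cite{Rsn67}.
\end{proof}

We use the following part of the classification of generic base sizes by Burness--Guralnick--Saxl \cite{BGS17}. Let $\mathbf G$ be $\mathrm{PSp}_{2g}(\CC)$ with $g\ge4$, or $\mathrm{PGL}_m(\CC)$ with $m\ge3$ odd. Let $Q$ be a maximal closed subgroup of one of these two kinds:
\begin{itemize}
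\item $Q^\circ$ is irreducible on the standard representation, and is not the orthogonal group in $\mathrm{PGL}_m$;
\item $Q\subset\mathrm{PGL}_m$ is the stabiliser of a decomposition of $\CC^m$ into $k\ge3$ subspaces of equal dimension.
\end{itemize}
Then $Q\cap sQs^{-1}=1$ for generic $s\in\mathbf G$.

\begin{proof}[Proof of Corollary~\ref{siegel}]
For $g\le3$ there are no such fibres, as is well known. Let $g\ge4$. The group $H_x$ is a proper irreducible subgroup of $\mathrm{PSp}_{2g}=\Aut(\g)$. Its normaliser lies in a maximal closed subgroup of the first kind, so $H_x$ is disjoint from itself. The Siegel variety has no special divisor when $g\ge3$, so $x$ is unlikely. Apply Theorem~\ref{main}(3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{kottwitz}]
Let $\mathsf D$ be the division algebra, $E$ its centre and $m\ge3$ its degree. Then $\Aut(\g_\CC)=\mathrm{PGL}_m\rtimes\Z/2$. By Theorem~\ref{main}(3), it suffices to show that every $H=H_x\ne G^\ad$ is disjoint from itself.

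We first find a closed subgroup $Q\subset\Aut(\g_\CC)$ containing the normaliser of $H$, with $Q^\circ$ reductive and $\dim Q<m^2/3$, such that $Q\cap sQs^{-1}\cap\mathrm{PGL}_m=1$ for generic $s$. The commutant of $\MT(A_x)$ in $\mathsf D$ is a division algebra. Its centre has some degree $k$ over $E$, and $k$ divides $m$. So $\CC^m$ has $k$ isotypic components, of equal dimension.

If $k\ge3$, take for $Q$ the normaliser of the corresponding Levi subgroup.

If $k=1$, take for $Q$ the normaliser of $H$. Then $Q^\circ$ is a proper irreducible subgroup. We claim that its representation on $\CC^m$ is not self-dual. Otherwise $H$ itself is irreducible, since a multiplicity $b>1$ would give a tensor factor $\mathrm{SL}_b$ with $b\ge3$. The map $-1$ on $\Lie H$ would then extend to a unique anti-automorphism of $\mathsf D\otimes_E\CC$. By uniqueness it would be defined over $E$, which is impossible in odd degree.

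So $Q\cap\mathrm{PGL}_m$ lies in a maximal subgroup of the first kind. If $Q^\circ$ is not simple, it lies in a tensor product $\mathrm{PGL}_a\times\mathrm{PGL}_b$ with $a,b\ge3$, and $\dim Q<2m^2/9$. If it is simple, the list of representations of small dimension gives $m\ge9$ and $\dim Q<3m$. In both cases $\dim Q<m^2/3$.

For generic $s$, a non-trivial element of $Q\cap sQs^{-1}$ is now an outer involution. As $m$ is odd, these form one conjugacy class $\mathcal C$, of dimension $(m^2+m-2)/2$. The involutions of $Q$ form finitely many $Q^\circ$-classes. Each has dimension at most that of a Borel subgroup of $Q^\circ$. Hence
\[
2\dim(\mathcal C\cap Q)\le\dim Q+\operatorname{rank}Q<\frac{m^2}3+m-1\le\dim\mathcal C .
\]
The set of $s$ such that $\mathcal C$ meets $Q\cap sQs^{-1}$ has dimension at most
\[
2\dim(\mathcal C\cap Q)+\dim\mathrm{PGL}_m-\dim\mathcal C<\dim\mathrm{PGL}_m .
\]
So $Q\cap sQs^{-1}=1$ for generic $s$.
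\end{proof}

\begin{proof}[Proof of Corollary~\ref{k3}]
Let $W$ be the generic transcendental Hodge structure. Its Hodge group is $\mathrm{SO}(W)$ \cite{Zar83}. On a finite cover of $C$, the Kuga--Satake abelian scheme satisfies \eqref{hyp}, and $\Aut(\g_\CC)=\mathrm O(W_\CC)/\{\pm1\}$.

Let $x_0$ be the given fibre, and let $x$ have transcendental rank at most $n-n_0$. Let $\Pi_0$ and $\Pi$ be the subspaces of $W_\CC$ spanned by the Hodge classes at $x_0$ and at $x$. They are non-degenerate, and $\dim\Pi_0+\dim\Pi\ge n$. So $\Pi_0+s\Pi=W_\CC$ for generic $s\in\mathrm{SO}(W_\CC)$. Moreover $d(x)\ge\dim\Pi\ge n_0\ge2$. By Theorem~\ref{main}(2), it remains to check \eqref{disj}.

Up to sign, the two cosets in \eqref{disj} act on $\Pi_0$ and $\Pi$ by fixed isometries $\nu_0$ and $\nu$. An element of the intersection lifts to $\varphi\in\mathrm O(W_\CC)$ that equals $\nu_0$ on $\Pi_0$ and $\epsilon s\nu s^{-1}$ on $s\Pi$, for a sign $\epsilon$. Then
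\[
\epsilon\langle s\nu u,\nu_0u_0\rangle=\langle su,u_0\rangle\qquad(u\in\Pi,\ u_0\in\Pi_0).
\]
For a given $\epsilon$, either this fails for generic $s$, or it holds for all $s$. In the second case $\epsilon\nu\otimes\nu_0=1$, because $\mathrm{SO}(W_\CC)$ spans $\End W_\CC$. So $\nu_0$ and $\epsilon\nu$ are the same scalar $\pm1$. For generic $s$ this gives $\varphi=\pm1$, as required.
\end{proof}

\end{document}
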